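\documentclass[12pt]{article}
\usepackage[intlimits]{amsmath}
\usepackage{amsfonts,amssymb,amsthm}

\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Summability and torsion in $K$-homology\\ of finite complexes}
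\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
We determine which $K$-homology classes of a finite complex can be
represented by operators commuting modulo a Schatten ideal. For
$p>1$, a class has a $p$-summable representative if and only if it
comes from a skeleton of dimension less than $p$. This solves
Douglas's problem on smooth extensions of finite complexes, whose
answer was known modulo torsion. The proof writes the Poincar\'e dual
of a class as the index of a family of Toeplitz operators and shows
that summability makes this family invertible off a small set.
\end{abstract}

\section{Introduction}

Let $T_1,\dots,T_d$ be bounded self-adjoint operators with compact
commutators, and let $X\subset\R^d$ be their joint essential spectrum.
By Brown--Douglas--Fillmore theory \cite{BDF}, these operators
determine an element of the group
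$$
\Ext(X)\simeq K_1(X).
$$
An element is called \emph{$\cL^q$-smooth} if the operators defining
it can be chosen with commutators in the Schatten ideal $\cL^q$. The
problem of describing the smooth elements in terms of the topology of
$X$ goes back to Douglas \cite{Dou}, after the work of Helton and Howe
\cite{HeHo} on trace class commutators. Douglas and Voiculescu
\cite{DoVo} studied it for spheres, and Connes \cite{Con} introduced
the parallel notion of a $p$-summable Fredholm module. The strongest
general result known to us is due to Gong \cite{Gong}: if $X$ is a
finite complex and $n$ is a positive integer, then, \emph{modulo
torsion}, the $\cL^n$-smooth elements are those coming from the
$(2n-1)$-skeleton. This gives no information when $K_1(X)$ is finite,
as it is for $X=\R P^{2n}$.

Here we solve the problem for finite complexes, with torsion included
and for all real $q>1/2$:
\begin{equation}\label{answer}
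x\text{ is $\cL^q$-smooth}\quad\Longleftrightarrow\quad
x\text{ comes from a skeleton of dimension}<2q.
\end{equation}
The same description, with $p$ in place of $2q$, holds for
$p$-summable Fredholm modules and spectral triples of either parity
(Theorem~\ref{main} and Corollary~\ref{schatten}). For instance, an
element of order $2^i$ in $K_1(\R P^{2n})$ is $\cL^q$-smooth exactly
when $q>i-1/2$.

What makes torsion hard is that the usual obstructions to smoothness
are traces, and traces vanish on elements of finite order. We replace
them by a family index. A similar index appears in the work of
Nazaikinskii, Savin, and Sternin
\cite{NSS} on manifolds with edges. There the obstruction to lifting a
$K$-homology class is identified, by the Poincar\'e isomorphism, with
the index of a family of operators in the fibers, which arises from a
fiberwise Toeplitz extension. Such an index retains all torsion. Our
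fibers are balls of radius $\varepsilon$, and the family is
parametrized by their centers. We prove that, for a $p$-summable
class, it is invertible off so few balls that the class can be pushed
into a skeleton of dimension less than $p$. For the converse we
realize all classes of a singular space by twisting a Dirac operator,
as is also done in \cite{NSS}. Our Dirac operator lives on the complement of
the space in a sphere.

\section{Geometry}

\paragraph{Skeleta.}
By $K_j$ we denote analytic $K$-homology \cite{HiRo}, the subscript
being read modulo~$2$. Let $X$ be a finite simplicial complex with
skeleta $X^{(k)}$. We put
$$
\cF_kK_j(X)=\operatorname{Im}\bigl(K_j(X^{(k)})\longrightarrow
K_j(X)\bigr).
$$
By cellular approximation, this subgroup contains the image of
$K_j(N)$ under any continuous map to $X$ from a finite complex $N$ of
dimension at most $k$. Since $X^{(k+1)}/X^{(k)}$ is a wedge of
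$(k+1)$-spheres, we have $K_k(X^{(k+1)},X^{(k)})=0$, and hence
\begin{equation}\label{parity}
\cF_{k+1}K_k(X)=\cF_kK_k(X).
\end{equation}
Lipschitz functions on $X$ are defined by means of any simplexwise
linear embedding in a Euclidean space.

\paragraph{1. Cycles and operator ideals.}
Let $s_1(C)\ge s_2(C)\ge\dots$ be the singular values of a compact
operator $C$. Besides the Schatten ideals $\cL^p$ with norms
$\|\cdot\|_p$, we use the ideals
$$
\cI_p=\{C\mid s_n(C)=O(n^{-1/p})\},\qquad
\cI^0_p=\{C\mid s_n(C)=o(n^{-1/p})\}.
$$
They are Banach ideals for $p>1$. One has
\begin{equation}\label{ideals}
\cI_r\subset\cL^p\subset\cI_p^0\quad(r<p),\qquad
\cI_p\cI_p\subset\cI_{p/2},\qquad \cI^0_p\cI^0_p\subset\cI^0_{p/2}.
\end{equation}

All Hilbert spaces are separable and all representations of $C(X)$ are
unital. We write $f$ for the operator representing a function $f$. A
\emph{Fredholm module} is a representation together with a bounded
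self-adjoint $F$ such that $F^2-1$ and all $[F,f]$ are compact. A
\emph{spectral triple} is a representation together with a
self-adjoint $\cD$ with compact resolvent such that the functions in
some dense $*$-subalgebra preserve the domain of $\cD$ and have
bounded commutators with $\cD$. Its class is that of $F=\sgn\cD$,
where $\sgn0=0$. In the even case, the space is graded, the functions
are even, and $F$ and $\cD$ are odd. An \emph{extension} is a unital
$*$-homomorphism $\tau$ of $C(X)$ into the Calkin algebra.

\begin{definition}\label{defsmooth}
Let $\cJ$ be one of the above ideals. A Fredholm module is
\emph{$\cJ$-summable} if $[F,f]\in\cJ$ for a dense set of $f\in C(X)$.
An extension $\tau$ is \emph{$\cJ$-smooth} if there are real functions
$f_\alpha\in C(X)$ separating the points of $X$ and self-adjoint lifts
$T_\alpha$ of $\tau(f_\alpha)$ with $[T_\alpha,T_\beta]\in\cJ$.
\end{definition}

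These requirements are deliberately weak. The stricter ones in common
use select the same classes (Remark~\ref{strict}).

\paragraph{2. Poincar\'e isomorphisms.}
We need two classical forms of duality.

First, let $\Omega$ be a complete Riemannian spin manifold of
dimension $d$ that has the homotopy type of a finite complex, and let
$K^0(\Omega)$ be the Grothendieck group of vector bundles on it. Then
twisting the Dirac operator gives an isomorphism \cite[\S4]{Kas2}
\begin{equation}\label{pd1}
K^0(\Omega)\longrightarrow K^{d}(C_0(\Omega)),\qquad
[E]\longmapsto[D_E].
\end{equation}

Second, let $U\subset\R^d$ be open. Let $K^c_j(U)$ be the direct limit
of the groups $K_j(B)$ over compact sets $B\subset U$, and let $K^*_c$
be $K$-theory with compact supports. Take the Bott generator of
$K^d_c(\R^d)$, supported in the unit ball. For
$\varepsilon<\dist(B,\R^d\setminus U)$, its pullback under
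$(z,y)\mapsto(z-y)/\varepsilon$ lies in $K^d_c(B\times U)$. The slant
product with this pullback is independent of $\varepsilon$ and defines
an isomorphism
\begin{equation}\label{pd2}
\cP_U\colon K^c_d(U)\longrightarrow K^0_c(U),
\end{equation}
which commutes with inclusions of open sets. This is the duality by
which analytic and topological $K$-homology are identified
\cite{Ati,Kas1}. As in \cite{Ati}, the slant product is the index of a
family of Fredholm operators; we write this family out in
Section~\ref{toeplitz}.

\paragraph{3. Sparse sets.}
Fix a positive integer $m$. Sets $Z_\varepsilon\subset\R^d$ depending
on a small parameter $\varepsilon>0$ will be called \emph{sparse} if
$Z_\varepsilon$ can be covered by $o(\varepsilon^{-m})$ balls of
radius $\varepsilon$ as $\varepsilon\to0$. The next lemma is an
elementary case of the deformation argument of Federer and Fleming
\cite{FeFl}.

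\begin{lemma}\label{deform}
Suppose that the sets $Z_\varepsilon$ are sparse and lie in a fixed
compact subset $B'$ of an open set $U\subset\R^d$. If $\varepsilon$ is
small, then $Z_\varepsilon$ has an open neighborhood $V\subset U$ such
that the inclusion $V\to U$ factors, up to homotopy, through a finite
complex of dimension at most $m-1$.
\end{lemma}

\begin{proof}
Divide $\R^d$ into cubes with vertices in $h\Z^d$, and let $N$ be the
union of the closed cubes meeting the $2h$-neighborhood of $B'$. We
fix $h$ so small that $N\subset U$. Let $\Sigma$ be the set of points
having at least $m$ coordinates in $h(\Z+1/2)$. This is a locally
finite union of planes of codimension $m$. It contains the centers of
all faces of dimension at least $m$, and radial projection of a face
from its center preserves the complement of $\Sigma$. Performing these
projections in dimensions $d,d-1,\dots,m$, we deform
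$N\setminus\Sigma$ into the $(m-1)$-skeleton of $N$.

Let $3\varepsilon<h$. Cover $Z_\varepsilon$ by $o(\varepsilon^{-m})$
balls of radius $\varepsilon$, each meeting $Z_\varepsilon$, and let
$V$ be the union of the concentric open balls of radius
$2\varepsilon$. For one such ball, the vectors $v$ with $|v|<h$ that
translate it onto a ball meeting $\Sigma$ form a set of measure
$O(\varepsilon^m)$. Thus the set of all $v$ with $|v|<h$ and
$(V+v)\cap\Sigma\ne\varnothing$ has measure $o(1)$. For small
$\varepsilon$, we can choose $v$ outside this set. The translations by
$tv$, $0\le t\le1$, move $V$ within $N$ into $N\setminus\Sigma$.
\end{proof}

\section{Families of Toeplitz operators}\label{toeplitz}

In this section, $m\ge2$ is an integer, $d\equiv m\pmod2$, $B$ is a
compact subset of an open set $U\subset\R^d$, and $x\in K_m(B)$. No
regularity of $B$ is required.

\begin{assumption}\label{ass}
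If $m$ is odd, then $x$ is the class of an extension $\tau$, and the
images under $\tau$ of the coordinate functions have self-adjoint
lifts $T_1,\dots,T_d$ with
$$
[T_i,T_j]\in\cI^0_{m/2}.
$$
If $m$ is even, then $x$ is the class of a Fredholm module with
$F^2=1$, and the operators $T_1,\dots,T_d$ representing the coordinate
functions satisfy
$$
[F,T_i]\in\cI^0_m.
$$
\end{assumption}

\paragraph{1. The family dual to a $K$-homology class.}
Write $\xi T=\sum\xi_iT_i$. For a smooth compactly supported matrix
function $f(z)=\int\widehat f(\xi)e^{i\xi z}d\xi$, we use the Weyl
calculus \cite{And}
$$
f(T)=\int\widehat f(\xi)\otimes e^{i\xi T}\,d\xi .
$$
It is linear, and $f(T)^*=f^*(T)$. For odd $m$, the operator $f(T)$ is
a lift of $\tau(f|_B)$. For even $m$, it is just the operator
representing $f|_B$. Put $f_y(z)=f((z-y)/\varepsilon)$, so that
\begin{equation}\label{weyl}
f_y(T)=\int e^{-i\xi y/\varepsilon}\,\widehat f(\xi)\otimes
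e^{i\xi T/\varepsilon}\,d\xi .
\end{equation}

Let $m$ be odd. The Bott generator is then given by a smooth unitary
matrix function $1+b$ with $b$ supported in the unit ball. Fix
$\kappa\in C_c(U)$ such that $0\le\kappa\le1$ and $\kappa=1$ near $B$,
and set
\begin{equation}\label{famodd}
A_\varepsilon(y)=1+\kappa(y)\,b_y(T),\qquad y\in U.
\end{equation}
If $\varepsilon$ is small, then $b_y|_B=0$ whenever $\kappa(y)\ne1$.
Hence \eqref{famodd} is a norm continuous lift of the unitaries
$\tau(1+b_y|_B)$, and it equals $1$ outside $\supp\kappa$.

Let $m$ be even. The Bott generator is then $[e]-[e_\infty]$, where
$e_\infty$ is a constant projection and $e=e_\infty+b$ is a smooth
projection-valued function with $b$ supported in the unit ball. Put
$e_y=e_\infty+b_y(T)$ and let
\begin{equation}\label{fameven}
A_\varepsilon(y)=e_y(1\otimes F)e_y,\qquad y\in U,
\end{equation}
act from the even part of the range of $e_y$ to the odd part. This
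operator is invertible if $\dist(y,B)>\varepsilon$. The analogous
family for $e_\infty$ is invertible everywhere and contributes nothing
to the index.

In either case, $A_\varepsilon$ is a Fredholm family invertible
outside a fixed compact subset of $U$, and the slant product
\eqref{pd2} is
\begin{equation}\label{index}
\cP_U(x)=\pm\ind A_\varepsilon\in K^0_c(U).
\end{equation}
The sign depends on conventions and plays no role.

\paragraph{2. Points of noninvertibility.}
By \eqref{weyl}, the parameter $y$ enters our operators through a
Fourier transform. This allows us to count exceptional values of $y$
by the Plancherel theorem, although the $T_i$ need not commute.

\begin{lemma}\label{count}
Let $G_\varepsilon(\xi)$, $\xi\in\R^d$, $0<\varepsilon\le1$, be norm
continuous operator functions of $\xi$, and let $w$ be a bounded
rapidly decreasing function with $\|G_\varepsilon(\xi)\|\le w(\xi)$.
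Suppose that for each $\delta\in(0,1)$ there is a decomposition
$G_\varepsilon=G'_\varepsilon+G''_\varepsilon$, with $G''_\varepsilon$
continuous in the trace norm, such that
$$
\|G'_\varepsilon(\xi)\|\le\delta w(\xi),\qquad
\|G''_\varepsilon(\xi)\|_1\le c_\delta(\varepsilon)w(\xi),\qquad
c_\delta(\varepsilon)=o(\varepsilon^{-m}).
$$
Then the sets
$\bigl\{y\bigm|\|\int e^{-i\xi y/\varepsilon}G_\varepsilon(\xi)\,d\xi\|
\ge1\bigr\}$ are sparse.
\end{lemma}

\begin{proof}
Put $R(v)=\int e^{-i\xi v}G_\varepsilon(\xi)\,d\xi$, and define
$R''(v)$ in the same way from $G''_\varepsilon$. The function $R$ is
Lipschitz with constant $M=1+\int|\xi|w(\xi)\,d\xi$. Fix $\delta$ with
$\delta\int w\le1/4$. If $\|R(v_0)\|\ge1$, then
$$
\|R''(v)\|_2\ge\|R''(v)\|\ge1/4\qquad\text{for }|v-v_0|<1/(2M).
$$
On the other hand,
$\|G''_\varepsilon\|_2^2\le\|G''_\varepsilon\|\,\|G''_\varepsilon\|_1
\le2c_\delta(\varepsilon)w^2$. The Plancherel theorem for functions
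with values in the Hilbert space $\cL^2$ gives
$$
\int\|R''(v)\|_2^2\,dv=(2\pi)^d\int\|G''_\varepsilon(\xi)\|_2^2\,d\xi
=o(\varepsilon^{-m}).
$$
Consequently, every $1$-separated subset of $\{v\mid\|R(v)\|\ge1\}$
has $o(\varepsilon^{-m})$ points. The unit balls centered at the
points of a maximal such subset cover the whole set. It remains to
substitute $v=y/\varepsilon$.
\end{proof}

\begin{proposition}\label{sparse}
The compact sets
$Z_\varepsilon=\{y\in U\mid A_\varepsilon(y)\text{ is not
invertible}\}$ are sparse.
\end{proposition}

\begin{proof}
Let $C\in\cI_q^0$ with $q>1$. Truncating the singular values of $C$ at
the level $\lambda$, we obtain a decomposition $C=C'+C''$ with
\begin{equation}\label{split}
\|C'\|\le\lambda,\qquad
\|C''\|_1=\int_\lambda^\infty\#\{n\mid s_n(C)>t\}\,dt
=o(\lambda^{1-q})\quad\text{as }\lambda\to0.
\end{equation}

\paragraph{A. The even case.}
Since $(e_yFe_y)^2=e_y-e_yF(1-e_y)Fe_y$, the operator
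$A_\varepsilon(y)$ is invertible if $\|[F,e_y]\|<1$. By \eqref{weyl},
$$
[F,e_y]=\int e^{-i\xi y/\varepsilon}G_\varepsilon(\xi)\,d\xi,\qquad
G_\varepsilon(\xi)=\widehat b(\xi)\otimes[F,e^{i\xi T/\varepsilon}].
$$
The last commutator has norm at most $2$, and
$$
[F,e^{i\xi T/\varepsilon}]=\frac i\varepsilon\sum_j\xi_j\int_0^1
e^{is\xi T/\varepsilon}\,[F,T_j]\,e^{i(1-s)\xi T/\varepsilon}\,ds.
$$
Split each $[F,T_j]$ according to \eqref{split} with $q=m$ and
$\lambda=\delta\varepsilon$. The first parts contribute an operator of
norm at most $d\delta|\xi|$, and the second parts contribute an
operator of trace norm at most $o(\varepsilon^{-m})|\xi|$. Thus
Lemma~\ref{count} applies, with $w$ a multiple of
$(1+|\xi|)\|\widehat b(\xi)\|$.

\paragraph{B. The odd case.}
Consider the operators
$$
\Delta(\xi,\eta)=e^{i\xi T}e^{i\eta T}-e^{i(\xi+\eta)T},\qquad
\|\Delta(\xi,\eta)\|\le2.
$$
Differentiating $e^{i(1-s)(\xi+\eta)T}e^{is\xi T}e^{is\eta T}$ with
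respect to $s$, we find that
$$
\Delta(\xi,\eta)=-\int_0^1\!\!\int_0^s
e^{i(1-s)(\xi+\eta)T}e^{it\xi T}\,[\xi T,\eta T]\,
e^{i(s-t)\xi T}e^{is\eta T}\,dt\,ds.
$$
Split each $[T_i,T_j]$ according to \eqref{split} with $q=m/2>1$ and
$\lambda=\delta\varepsilon^2$. We obtain $\Delta=\Delta'+\Delta''$,
where $\Delta''$ is continuous in the trace norm and
\begin{equation}\label{defect}
\|\Delta'(\xi,\eta)\|\le d\delta\varepsilon^2|\xi||\eta|,\qquad
\|\Delta''(\xi,\eta)\|_1\le o(\varepsilon^{2-m})|\xi||\eta|.
\end{equation}
Since $A_\varepsilon(y)=1$ where $\kappa(y)=0$, there are two regions
to examine.

\textbf{1. $\kappa(y)=1$.} The unitarity of $1+b$ means that
$b+b^*=-b^*b=-bb^*$. Therefore,
$A_\varepsilon(y)^*A_\varepsilon(y)-1$ and
$A_\varepsilon(y)A_\varepsilon(y)^*-1$ have the form
$f_y(T)g_y(T)-(fg)_y(T)$, with $(f,g)=(b^*,b)$ and $(f,g)=(b,b^*)$,
respectively. If both have norm less than $1$, then $A_\varepsilon(y)$
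is invertible. Now
\begin{gather*}
f_y(T)g_y(T)-(fg)_y(T)=\int e^{-i\zeta y/\varepsilon}
G_\varepsilon(\zeta)\,d\zeta,\\
G_\varepsilon(\zeta)=\int\widehat f(\xi)\,\widehat g(\zeta-\xi)\otimes
\Delta\Bigl(\frac\xi\varepsilon,\frac{\zeta-\xi}\varepsilon\Bigr)\,d\xi.
\end{gather*}
By \eqref{defect}, Lemma~\ref{count} applies, with $w(\zeta)$ a
multiple of
$$
\int\|\widehat f(\xi)\|\,\|\widehat g(\zeta-\xi)\|\,
(1+|\xi||\zeta-\xi|)\,d\xi.
$$

\textbf{2. $0<\kappa(y)<1$.} Here $A_\varepsilon(y)$ is invertible if
$\|b_y(T)\|<1$. The closure of this region is compact and disjoint
from $B$. Fix $\theta\in C_c^\infty(\R^d)$ that vanishes on $B$ and
equals $1$ near this closure. For small $\varepsilon$ and all $y$ in
the region, we have $b_y=\theta b_y$. Hence
$b_y(T)=\int e^{-i\xi y/\varepsilon}G_\varepsilon(\xi)\,d\xi$, where
\begin{align*}
G_\varepsilon(\xi)&=\widehat b(\xi)\otimes
\int\widehat\theta(\eta)\,e^{i(\eta+\xi/\varepsilon)T}d\eta\\
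&=\widehat b(\xi)\otimes\Bigl(\theta(T)e^{i\xi T/\varepsilon}
-\int\widehat\theta(\eta)\,\Delta(\eta,\xi/\varepsilon)\,d\eta\Bigr).
\end{align*}
The operator $\theta(T)$ is compact and independent of $\varepsilon$.
It is therefore the sum of an operator of norm at most $\delta$ and a
finite rank operator independent of $\varepsilon$. The remaining
integral is split by \eqref{defect}. Thus Lemma~\ref{count} applies
once more, with $w$ a multiple of $(1+|\xi|)\|\widehat b(\xi)\|$.

In the odd case we have covered $Z_\varepsilon$ by three sparse sets.
This proves Proposition~\ref{sparse}.
\end{proof}

\paragraph{3. Lowering the dimension of a class.}

\begin{proposition}\label{lower}
Under Assumption~\ref{ass}, the image of $x$ in $K^c_m(U)$ lies in the
image of $K_m(N)$ under a continuous map $N\to U$, where $N$ is a
finite complex of dimension at most $m-1$.
\end{proposition}

\begin{proof}
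By Proposition~\ref{sparse}, we can choose $\varepsilon$ and a
neighborhood $V$ of $Z_\varepsilon$ as in Lemma~\ref{deform}. Consider
the commutative diagram
$$
\begin{array}{ccccc}
K^c_m(V)&\longrightarrow&K^c_m(U)&&\\[1mm]
\cP_V\downarrow\ \ &&\ \ \downarrow\cP_U&&\\[1mm]
K^0_c(V)&\longrightarrow&K^0_c(U)&\longrightarrow&K^0_c(U\setminus V),
\end{array}
$$
whose bottom row is exact. The family $A_\varepsilon$ is invertible on
$U\setminus V$. By \eqref{index}, the restriction of $\cP_U(x)$ to
$U\setminus V$ is zero. Since the vertical mappings are isomorphisms,
the image of $x$ in $K^c_m(U)$ comes from $K^c_m(V)$. The assertion
now follows from the choice of $V$ and homotopy invariance.
\end{proof}

\section{Cycles obtained from twisted Dirac operators}

We turn to the construction of summable cycles.

\begin{proposition}\label{exist}
Let $Y$ be a finite simplicial complex of dimension at most $k$, where
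$k\ge1$. Then every element of $K_j(Y)$ is the class of a spectral
triple whose resolvent lies in $\cI_k$ and whose dense subalgebra
contains all Lipschitz functions.
\end{proposition}

The class will appear as the boundary of a Dirac operator on a
complete manifold. Relations between the summability of boundary
classes and the dimension of the boundary are familiar for limit sets
and hyperbolic groups \cite{Lott,EmNi}.

\begin{proof}
0. The classes admitting such a triple form a subgroup. The class of a
vertex has a one-dimensional triple, and so it suffices to treat
generators of the reduced group $\widetilde K_j(Y)$.

Fix a smooth odd function $\chi\colon\R\to[-1,1]$ with $\chi(t)=1$ for
$t\ge1$. Then $\varphi=-e^{i\pi\chi}-1$ has compact support, and
$\varphi(-t)=\overline{\varphi(t)}$. Fix a Schwartz function $\psi$
and a number $R$ such that
\begin{equation}\label{psi}
\sup|\psi-\varphi|\le1/40,\qquad\psi(-t)=\overline{\psi(t)},\qquad
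\supp\widehat\psi\subset[-R,R].
\end{equation}

1. \emph{The complement.} Take a large $d\ge k+2$ with
$d\equiv j+1\pmod2$. Embed $Y$ as a subcomplex in the boundary of a
$(d+1)$-simplex, which we identify with the round sphere $(S^d,g_0)$
by radial projection. Put $\Omega=S^d\setminus Y$. Let
$\rho\in C^\infty(\Omega)$ be a regularized distance to $Y$
\cite[Ch.~VI, \S2]{Ste}; thus $\rho$ is comparable to
$\dist(\cdot,Y)$ and $|\nabla^l\rho|\le C_l\rho^{1-l}$. The metric
$$
g=L^2\rho^{-2}g_0
$$
is complete. It has bounded geometry, as one sees by dilating a round
ball of radius comparable to $\rho(z)$ about each $z$ to unit size.
Since $|d\log\rho|_g\le C_1/L$, we can fix $L$ so large that
\begin{equation}\label{slow}
(R+2)\sup|d\log\rho|_g\le1/2.
\end{equation}

Choose a maximal $1$-separated set $\{z_a\}$ in $(\Omega,g)$ and a
partition of $\Omega$ into Borel sets $Q_a$, each contained in the
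unit ball about $z_a$. Put $\Lambda_a=1/\rho(z_a)$. The round volume
of $\{\rho<t\}$ is $O(t^{d-k})$. Summing over dyadic layers, we see
that the $g$-volume of $\{\rho>t\}$ is $O(t^{-k})$. The balls of
radius $1/2$ about the $z_a$ are disjoint and have volumes bounded
below, and hence
\begin{equation}\label{weyllaw}
\#\{a\mid\Lambda_a\le\lambda\}=O(\lambda^k).
\end{equation}
Let $y_a$ be a point of $Y$ nearest to $z_a$ in the round metric, and
define $r\colon\Omega\to Y$ by $r|_{Q_a}=y_a$. The round distance
between $z$ and $r(z)$ is $O(\rho(z))$.

2. \emph{The twisting bundles.} After barycentric subdivision, $Y$ is
a full subcomplex of the sphere. Let $Y'$ be the subcomplex spanned by
the remaining vertices, and let $t(z)$ be the sum of the barycentric
coordinates of $z$ at these vertices. Then $t\ge c\rho$ with $c>0$.
Dividing these coordinates by $t$ and discarding the others, we obtain
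a deformation retraction $\Omega\to Y'$. Its local Lipschitz constant
in the round metric is $O(1/\rho)$, and so it is Lipschitz with
respect to $g$.

Every vector bundle $E$ on $\Omega$ is pulled back from $Y'$. Hence it
is isomorphic to the range of a matrix projection $e$ that is
Lipschitz with respect to $g$. After smoothing, we can assume that $e$
is smooth and $|de|_g$ is bounded. The curvature $e\,de\wedge de$ of
the induced connection is then bounded. We give $\Omega$ the spin
structure of the sphere and denote by $D=D_E$ the twisted Dirac
operator in $H=L^2(\Omega,S\otimes E)$. For even $d$, the grading is
denoted by $\gamma$.

The inclusion $Y\to S^d$ is null-homotopic, and so the boundary
mapping
$$
\partial\colon K^d(C_0(\Omega))\longrightarrow\widetilde K_j(Y)
$$
is onto. By \eqref{pd1}, the classes $\partial[D_E]$ generate
$\widetilde K_j(Y)$.

3. \emph{A Fredholm module for $\partial[D]$.} Let $f\in C(Y)$ act on
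$H$ as multiplication by $f\circ r$, and consider the unitary operator
$W=-e^{i\pi\chi(D)}=1+\varphi(D)$. We claim that $\pm\partial[D]$ is
represented by
\begin{equation}\label{module}
F=\gamma W\ \text{ on }H\quad(d\text{ even}),\qquad
F=\begin{pmatrix}0&W^*\\W&0\end{pmatrix}\ \text{ on }H\oplus H
\quad(d\text{ odd}).
\end{equation}

We use the description of $\partial$ by dual algebras
\cite[\S\S5.3, 5.4, 8.5]{HiRo}. Let $H_Y$ be an ample representation
of $C(Y)$, and let $C(S^d)$ act on $H\oplus H_Y$ by multiplication on
$H$ and by restriction on $H_Y$. Let $\mathfrak D$ be the commutant of
this action modulo compact operators. Let $\mathfrak C\subset
\mathfrak D$ be the ideal of operators whose products with
$C_0(\Omega)$ are compact. The commutant $\mathfrak D_Y$ of $C(Y)$ on
$H_Y$ modulo compact operators is contained in $\mathfrak C$, and this
inclusion is an isomorphism in $K$-theory. The mapping $\partial$ is
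the $K$-theory boundary mapping of the pair $(\mathfrak D,\mathfrak
C)$, followed by
$K_{j+1}(\mathfrak C)\simeq K_{j+1}(\mathfrak D_Y)=\widetilde K_j(Y)$.

For $f\in C^\infty(S^d)$, the function $|df|_g$ tends to zero at
infinity in $\Omega$, so that $[D,f](D+i)^{-1}$ is compact. It follows
by the resolvent formula that $\chi(D)\in\mathfrak D$ and that
functions of $D$ vanishing at infinity lie in $\mathfrak C$. For odd
$d$, the exponential mapping takes the class of $(1+\chi(D))/2$ to
$\pm[W]$. For even $d$, the unitary $W_0=e^{i\pi\chi(D)/2}$ is
congruent to $i\chi(D)$ modulo $\mathfrak C$, and
$W_0^*\gamma W_0=-\gamma W$. Hence the index mapping gives
$\pm([(1+\gamma W)/2]-[(1+\gamma)/2])$.

Finally, let $\mathfrak D'_Y$ be the commutant modulo compact
operators of the action of $C(Y)$ on $H\oplus H_Y$. If
$\widetilde f\in C(S^d)$ extends $f\in C(Y)$, then
$f\circ r-\widetilde f$ is a bounded function tending to zero at
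infinity in $\Omega$. Therefore,
$\mathfrak D_Y\subset\mathfrak C\subset\mathfrak D'_Y$. The composite
inclusion induces the canonical identification of the $K$-groups for
two ample representations. So we may read off $\partial[D]$ in
$\mathfrak D'_Y$. There the projection $(1+\gamma)/2$ commutes exactly
with $C(Y)$ and has zero class. This proves the claim.

4. \emph{Discretization.} By the Rellich lemma, applied in the uniform
charts of step~1, for each $\eta>0$ there are subspaces
$H_a\subset L^2(Q_a,S\otimes E)$, of dimension bounded independently
of $a$, such that
$$
\dist(s|_{Q_a},H_a)\le\eta\,\|s\|_{H^1(B_g(z_a,2))}
$$
for all sections $s$ of class $H^1$. For even $d$, we take $H_a$ to be
graded. Let $\Pi$ be the projection onto $\bigoplus H_a$; it commutes
with $C(Y)$. The balls $B_g(z_a,2)$ have bounded overlap, and the
Lichnerowicz formula gives $\|s\|_{H^1}\le C\|(D+i)s\|$. Thus
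$\|(1-\Pi)(D+i)^{-1}\|=O(\eta)$. Fix $\eta$ so small that
$\|\psi(D)-\Pi\psi(D)\Pi\|\le1/40$.

Replace $W$ in \eqref{module} by $1+\Pi\psi(D)\Pi$. By \eqref{psi},
the resulting operator is self-adjoint and lies within $1/20$ of the
symmetry $F$. It is the direct sum of a degenerate module on the
kernel of $\Pi$ and an operator $\Phi$ on the range of $\Pi$. (For odd
$d$, all spaces are doubled from now on.) We have
\begin{equation}\label{phi}
0.95\,\|v\|\le\|\Phi v\|\le1.05\,\|v\|.
\end{equation}

By finite propagation speed, the matrix entry
$\Phi_{ab}\colon H_b\to H_a$ is zero unless
$\dist_g(z_a,z_b)\le R+2$. Hence each row and each column contains a
bounded number of nonzero entries. For such an entry and a Lipschitz
function $f$ on $Y$, \eqref{slow} gives
\begin{equation}\label{band}
|\log\Lambda_a-\log\Lambda_b|\le1/2,\qquad
|f(y_a)-f(y_b)|\le C_f(\Lambda_a\Lambda_b)^{-1/2}.
\end{equation}
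Let $\Lambda$ act on $H_a$ as the scalar $\Lambda_a$. By
\eqref{weyllaw} and \eqref{band},
\begin{equation}\label{bounded}
\Lambda^{-1}\in\cI_k,\qquad
\Lambda^{1/2}[\Phi,f]\Lambda^{1/2}\ \text{ is bounded}.
\end{equation}
In particular, $\Phi$ commutes with $C(Y)$ modulo compact operators.
The segment joining $F$ to its modification consists of invertible
self-adjoint operators with this property, and their signs form an
operator homotopy. Thus $\sgn\Phi$ represents $\pm\partial[D]$.

5. \emph{The unbounded operator.} Let $v$ and $v'$ be unit vectors
with finitely many nonzero components. By \eqref{band}, the function
$t\mapsto(\Lambda^{it}\Phi\Lambda^{-it}v,v')$ is a trigonometric sum
with frequencies in $[-1/2,1/2]$. It is bounded by $\|\Phi\|$ on $\R$.
By Bernstein's inequality, its $n$th derivative is bounded by
$2^{-n}\|\Phi\|$. Summing the Taylor series at $t=-i/2$, we find that
$\Phi_1=\Lambda^{1/2}\Phi\Lambda^{-1/2}$ satisfies
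\begin{equation}\label{close}
\|\Phi_1-\Phi\|\le(e^{1/4}-1)\|\Phi\|<1/2.
\end{equation}
In view of \eqref{phi}, $\Phi_1$ is invertible. On the domain of
$\Lambda$, set
$$
\cD=\Phi_1\Lambda .
$$
Vectors with finitely many components form a core, and on them
$\cD=\Lambda^{1/2}\Phi\Lambda^{1/2}$. Thus $\cD$ is symmetric and
bijective, and hence self-adjoint. By \eqref{bounded},
$\cD^{-1}=\Lambda^{-1}\Phi_1^{-1}\in\cI_k$, and $[\cD,f]$ is bounded
for Lipschitz $f$. All functions commute with $\Lambda$ and so
preserve the domain.

To identify the class of this triple, we use a positivity argument as
in \cite{Kuc}. If $v$ is in the core and $u=\Lambda^{1/2}v$, then
\eqref{phi} and \eqref{close} give
$$
\re(\cD v,\Phi v)=\re(\Phi u,\Phi_1u)\ge0 .
$$
The inequality $\re(\cD v,\Phi v)\ge0$ extends to the domain of $\cD$.
Now let $v$ be arbitrary and put $v_\lambda=(\cD^2+\lambda^2)^{-1}v$.
Then
$$
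\re(\cD v_\lambda,\Phi v)=\re(\cD^2v_\lambda,\Phi\cD v_\lambda)
+\lambda^2\re(\cD v_\lambda,\Phi v_\lambda)\ge0 .
$$
Since $(\sgn\cD)v=\frac2\pi\int_0^\infty\cD v_\lambda\,d\lambda$, it
follows that $\Phi\sgn\cD+(\sgn\cD)\Phi\ge0$. Therefore, the segment
joining $\Phi$ and $\sgn\cD$ consists of invertible operators. As in
step~4, we conclude that $\cD$ represents $\pm\partial[D]$. This
proves Proposition~\ref{exist}.
\end{proof}

\section{Classification of summable classes}

\paragraph{1. Main theorem.}

\begin{theorem}\label{main}
Let $X$ be a finite simplicial complex, let $k\ge1$ be an integer, and
let $x\in K_k(X)$. The following conditions are equivalent:
\begin{enumerate}
\item[\rm(i)] $x\in\cF_kK_k(X)$;
\item[\rm(ii)] $x$ is the class of a spectral triple over the algebra
of Lipschitz functions with resolvent in $\cI_k$;
\item[\rm(iii)] $x$ is the class of a Fredholm module with
$[F,f]\in\cI_k$ for all Lipschitz functions $f$;
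\item[\rm(iv)] $x$ is the class of an $\cI^0_{k+2}$-summable Fredholm
module.
\end{enumerate}
For odd $k$, they are also equivalent to the condition
\begin{enumerate}
\item[\rm(v)] $x$ is the class of an $\cI^0_{(k+2)/2}$-smooth
extension.
\end{enumerate}
Conditions {\rm(i)} and {\rm(iv)} remain equivalent for $k=0$.
\end{theorem}

\begin{proof}
0. Proposition~\ref{exist} with $Y=X^{(k)}$ shows that (i) implies
(ii). Clearly, (iii) implies (iv). For $k=0$, a class satisfying (i)
has a finite-dimensional representative, and hence satisfies (iv).

1. Let us deduce (iii) from (ii) by an inequality of \cite{SWW}. One
has $\sgn\cD=\frac1\pi\int_\R(\cD+i\lambda)^{-1}d\lambda$ as a
principal value, and
$$
[(\cD+i\lambda)^{-1},f]=-(\cD+i\lambda)^{-1}[\cD,f](\cD+i\lambda)^{-1}.
$$
Hence, for $v$ orthogonal to the finite-dimensional kernel of $\cD$,
\begin{equation}\label{sww}
|([\sgn\cD,f]v,v)|\le\frac{\|[\cD,f]\|}\pi
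\int_\R((\cD^2+\lambda^2)^{-1}v,v)\,d\lambda
=\|[\cD,f]\|\,(|\cD|^{-1}v,v).
\end{equation}
For real $f$, the operator $i[\sgn\cD,f]$ is self-adjoint. The minimax
principle, applied to it and to its negative, shows that it lies in
$\cI_k$.

2. Put $m=k+2$ and assume (iv). The point $0$ is at most an isolated
point of the spectrum of $F$. By the Cauchy integral formula,
$[F,f]\in\cI^0_m$ implies that $[\sgn F,f]$ and $[P,f]$ lie in
$\cI^0_m$, where $P$ is the positive spectral projection of $F$.

If $k$ is odd, then $x$ is the class of the extension $f\mapsto PfP$,
and
\begin{equation}\label{toep}
PfgP-PfP\cdot PgP=-P[P,f][P,g]P.
\end{equation}
By \eqref{ideals}, condition (v) holds.

If $k$ is even, we replace $F$ by $\sgn F$. We then add a
finite-dimensional graded space, on which $F=0$ and functions act by
their value at a vertex, so that the even and odd parts of $\ker F$
have equal dimensions. A finite rank perturbation now gives $F^2=1$.
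These changes preserve summability and alter $x$ by an element of
$\cF_0K_0(X)$.

3. It remains to deduce (i) from (v) for odd $k$, and from (iv) with
$F^2=1$ for even $k$. Embed $X$ as a polyhedron in $\R^d$ with
$d\equiv k\pmod2$, and let $\pi\colon U\to X$ be a retraction of an
open neighborhood.

We approximate the coordinate functions on $X$ by real functions
$h_1,\dots,h_d$ as follows. In the even case, we require that
$[F,h_i]\in\cI^0_m$. In the odd case, we take real polynomials in the
functions $f_\alpha$ of Definition~\ref{defsmooth}; these are dense by
the Stone--Weierstrass theorem. They have self-adjoint lifts in the
$*$-algebra generated by $1$ and the $T_\alpha$, which is commutative
modulo $\cI^0_{m/2}$.

If the approximation is close enough, then $h=(h_1,\dots,h_d)$ maps
$X$ into $U$ and $\pi\circ h$ is homotopic to the identity. The class
$h_*x$ on the compact set $B=h(X)$ satisfies Assumption~\ref{ass}. By
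Proposition~\ref{lower}, the class $x=\pi_*h_*x$ comes from a finite
complex of dimension at most $m-1=k+1$. Thus $x\in\cF_{k+1}K_k(X)$,
and \eqref{parity} gives (i). This proves Theorem~\ref{main}.
\end{proof}

\paragraph{2. Smooth extensions and Schatten ideals.}
Assertion \eqref{answer} is the case $p=2q$ of the following
statement.

\begin{corollary}\label{schatten}
Let $X$ be a finite simplicial complex, $x\in K_j(X)$, and $p>1$. Each
of the following conditions holds if and only if $x$ comes from a
skeleton of dimension less than $p$:
\begin{enumerate}
\item[\rm(a)] $x$ is the class of a spectral triple with resolvent in
$\cL^p$;
\item[\rm(b)] $x$ is the class of an $\cL^p$-summable Fredholm module;
\item[\rm(c)] {\rm(}for odd $j${\rm)} $x$ is the class of an
$\cL^{p/2}$-smooth extension.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $k\ge0$ be the integer with $k\equiv j\pmod2$ and $k<p\le k+2$. By
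\eqref{parity}, the condition on $x$ means that $x\in\cF_kK_k(X)$.
This implies (a) by Theorem~\ref{main}(ii) and \eqref{ideals}, or by
finite-dimensionality if $k=0$. Next, (a) implies (b) by \eqref{sww},
and (b) implies (c) by \eqref{toep}. Finally, by \eqref{ideals},
conditions (b) and (c) imply conditions (iv) and (v) of the theorem,
respectively.
\end{proof}

\begin{remark}\label{strict}
Suppose that (i) holds with $k$ odd. By (iii) and \eqref{toep}, the
extension has a positive linear lift that is multiplicative modulo
$\cI_{k/2}$ on all Lipschitz functions. Adding a faithful split
extension makes it injective. Thus the answer does not change if
smoothness is required to hold on all Lipschitz functions or, for a
manifold, on all smooth functions.
\end{remark}

\begin{example}
Let $X=\R P^{2n}$. Since $\widetilde K^0(X)\simeq\Z/2^n$ and
$K^1(X)=0$ \cite{AtiK}, the universal coefficient theorem gives
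$K_1(X)\simeq\Z/2^n$. The reduced homology of $X$ consists of the
groups $\Z/2$ in degrees $1,3,\dots,2n-1$. Hence the
Atiyah--Hirzebruch spectral sequence degenerates, and
$\cF_{2i-1}K_1(X)$ is the subgroup of order $2^i$ for $1\le i\le n$.
Consequently, for $q>1/2$, an element of order $2^i$ is
$\cL^q$-smooth if and only if $q>i-1/2$. All these elements have zero
Chern character.
\end{example}

\paragraph{3. Perturbation to commuting operators.}
Since Corollary~\ref{schatten} concerns the class itself and not its
multiples, it can be used to show that an extension splits. For
odd-dimensional spheres, results of this kind go back to \cite{DoVo}.

\begin{proposition}
Let $T_1,\dots,T_d$ be bounded self-adjoint operators with
$[T_i,T_j]\in\cL^q$, where $q>1/2$. Suppose that their joint essential
spectrum is homeomorphic to a finite simplicial complex $X$ and that
$H_l(X;\Z)=0$ for all odd $l<2q$. Then $(T_1,\dots,T_d)$ is a compact
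perturbation of a tuple of commuting self-adjoint operators.
\end{proposition}

\begin{proof}
The coordinate functions separate the points of $X$, and so the
operators define an $\cL^q$-smooth extension. By
Corollary~\ref{schatten}, its class lies in $\cF_kK_1(X)$ for some
$k<2q$. By the Atiyah--Hirzebruch spectral sequence, this group has a
finite filtration whose quotients are subquotients of the groups
$H_l(X;\Z)$ with odd $l\le k$. Hence the class is zero. By \cite{BDF},
the extension lifts to a representation of $C(X)$. The images of the
coordinate functions are the required commuting operators.
\end{proof}

\begin{thebibliography}{99}

\bibitem{And}
R.~F.~V. Anderson, The Weyl functional calculus, \emph{J. Funct.
Anal.} \textbf{4} (1969), 240--267.

\bibitem{AtiK}
M.~F. Atiyah, \emph{$K$-Theory}, Benjamin, New York, 1967.

\bibitem{Ati}
M.~F. Atiyah, Global theory of elliptic operators, in \emph{Proc. Int.
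Conf. on Functional Analysis and Related Topics (Tokyo, 1969)}, Univ.
of Tokyo Press, 1970, 21--30.

\bibitem{BDF}
L.~G. Brown, R.~G. Douglas, and P.~A. Fillmore, Extensions of
$C^*$-algebras and $K$-homology, \emph{Ann. of Math.} \textbf{105}
(1977), 265--324.

\bibitem{Con}
A.~Connes, Non-commutative differential geometry, \emph{Publ. Math.
IH\'ES} \textbf{62} (1985), 41--144.

\bibitem{Dou}
R.~G. Douglas, On the smoothness of elements of Ext, in \emph{Topics
in Modern Operator Theory}, Oper. Theory Adv. Appl. \textbf{2},
Birkh\"auser, 1981, 63--69.

\bibitem{DoVo}
R.~G. Douglas and D.~Voiculescu, On the smoothness of sphere
extensions, \emph{J. Operator Theory} \textbf{6} (1981), 103--111.

\bibitem{EmNi}
H.~Emerson and B.~Nica, $K$-homological finiteness and hyperbolic
groups, \emph{J. Reine Angew. Math.} \textbf{745} (2018), 189--229.

\bibitem{FeFl}
H.~Federer and W.~H. Fleming, Normal and integral currents, \emph{Ann.
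of Math.} \textbf{72} (1960), 458--520.

\bibitem{Gong}
G.~Gong, Smooth extensions for finite CW complexes, \emph{Trans. Amer.
Math. Soc.} \textbf{342} (1994), 343--358.

\bibitem{HeHo}
J.~W. Helton and R.~E. Howe, Integral operators: commutators, traces,
index and homology, in \emph{Lecture Notes in Math.} \textbf{345},
Springer, 1973, 141--209.

\bibitem{HiRo}
N.~Higson and J.~Roe, \emph{Analytic $K$-Homology}, Oxford Univ.
Press, 2000.

\bibitem{Kas1}
G.~G. Kasparov, Topological invariants of elliptic operators. I:
$K$-homology, \emph{Math. USSR Izv.} \textbf{9} (1975), 751--792.

\bibitem{Kas2}
G.~G. Kasparov, Equivariant $KK$-theory and the Novikov conjecture,
\emph{Invent. Math.} \textbf{91} (1988), 147--201.

\bibitem{Kuc}
D.~Kucerovsky, The $KK$-product of unbounded modules,
\emph{$K$-Theory} \textbf{11} (1997), 17--34.

\bibitem{Lott}
J.~Lott, Limit sets as examples in noncommutative geometry,
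\emph{$K$-Theory} \textbf{34} (2005), 283--326.

\bibitem{NSS}
V.~E. Nazaikinskii, A.~Yu. Savin, and B.~Yu. Sternin, Poincar\'e
isomorphism in $K$-theory on manifolds with edges, arXiv preprint,
November 2007.

\bibitem{SWW}
E.~Schrohe, M.~Walze, and J.-M. Warzecha, Construction de triplets
spectraux \`a partir de modules de Fredholm, \emph{C. R. Acad. Sci.
Paris S\'er. I} \textbf{326} (1998), 1195--1199.

\bibitem{Ste}
E.~M. Stein, \emph{Singular Integrals and Differentiability Properties
of Functions}, Princeton Univ. Press, 1970.

\end{thebibliography}

\end{document}
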